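\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\mc}{\mathcal}
\newcommand{\pk}{{\mathfrak a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\med}{med}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Asymptotics of height correlations in the planar Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the stationary Abelian sandpile on $\Z^2$, correlations of the minimal height are determinantal and decay like $r^{-4}$. The three other heights are non-local functions of the associated uniform spanning tree. Logarithmic conformal field theory predicts that their correlations decay like $r^{-4}\log^2r$.

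We prove this prediction, with the predicted constants, for every pair of non-minimal heights. The main tool is a representation of ratios of Laplacian determinants through Poisson operators, which gives an expansion that is uniform over all local configurations of the tree. It is combined with crossing estimates for the tree, and the constants are identified by a computation in the half-plane.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Abelian sandpile \cite{BTW,Dhar} is a standard model of self-organized criticality; see the surveys \cite{Jarai,Ruelle}. On the square lattice each site carries a height in $\{0,1,2,3\}$. The stationary measure in a finite domain is uniform on the recurrent configurations, which are in bijection with spanning trees \cite{MD92}.

Majumdar and Dhar \cite{MD91} observed that the height $0$ corresponds to a local event for the tree. They found that it has probability $p_0=2(\pi-2)/\pi^3$, and that its covariance at distance $r$ is asymptotic to $-p_0^2/(2r^4)$. The conformal covariance of this field was established by D\"urre \cite{Durre}.

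The other heights depend on which neighbors of a site are its descendants in the tree, and no finite neighborhood determines this. Their probabilities were expressed as integrals by Priezzhev \cite{Pri}, and closed forms were proved in \cite{PPR,KW}. Piroux and Ruelle \cite{PR} and Jeng, Piroux and Ruelle \cite{JPR} found logarithmic corrections to these probabilities in a half-plane. On this basis they identified the non-minimal heights with a logarithmic field in a conformal field theory of central charge $-2$, and predicted covariances of order $r^{-4}\log^2r$ in the plane.

Lattice computations have confirmed the theory for correlations with a \emph{single} non-minimal height in the bulk. Poghosyan, Grigorev, Priezzhev and Ruelle \cite{PGPR} obtained the order $r^{-4}\log r$ for the covariance of a minimal and a non-minimal height. Poncelet and Ruelle \cite{PonR} allowed several minimal heights, using the twisted Laplacian calculus of Kenyon and Wilson \cite{KW}. To our knowledge the case of two non-minimal heights has remained open, as has the asymptotic covariance of the height itself.

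Our main result, Theorem \ref{Thm:main}, gives the leading asymptotics in all these cases. We do not look for an exact two-point formula. The method comes instead from the work of Dub\'edat and Gheissari \cite{DG} on toroidal dimers. They write a ratio of Laplacian determinants as the determinant of a Poisson operator between two well-separated cycles, and control it by estimates on harmonic measure, with no need for regularity or reversibility of the graph. That robustness is what we use. Conditioning the tree to contain some oriented paths replaces the lattice by an arbitrary non-reversible network, and the resulting determinant can still be expanded with a uniform error (Lemma \ref{Lem:expand}).

Several other ingredients are borrowed. The passage from heights to descendants follows \cite{MD92,Pri}. The recursion in Section \ref{Sec:cross} is in the spirit of Kesten's separation of arms \cite{Kesten}. Crossing exponents of the tree are studied in \cite{ABNW,Kenyon}; we prove the bounds we need directly, because they must hold up to constants at all scales. The half-plane asymptotics in Section \ref{Sec:half} are due to \cite{PR,JPR}, and we include a short derivation from an identity of \cite{KW}. Conformal field theory also predicts the terms of order $r^{-4}\log r$ and $r^{-4}$, which we do not identify.

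Section 2 fixes notation, and Section 3 states the results. Determinant ratios are expanded in Section 4, and crossings are estimated in Section 5. The constants are computed in Section 6. The proof of the theorem is completed in Section 7.

\section{Set-up and notation}

\subsection{Basic structures}

\subsubsection{The lattice}

We write $|u|$ for the Euclidean norm and $\|u\|$ for the sup norm. Set
$$B(x,\rho)=\{u\in\Z^2:\|u-x\|\le\rho\},\qquad A(x;\sigma,\rho)=\{u\in\Z^2:\sigma\le\|u-x\|\le\rho\},$$
and omit $x$ when $x=0$. A \emph{dyadic} integer is one of $2,4,8,\dots$. Constants $c,C$ and implied constants are absolute unless otherwise indicated.

The Laplacian is $\Delta f(u)=\sum_{v\sim u}(f(u)-f(v))$. The potential kernel $\pk$ satisfies $\Delta\pk=-\delta_0$ and $\pk(0)=0$. One has $\pk(1,1)=1/\pi$, $\pk(2,0)=1-2/\pi$ and, by \cite{FU},
\begin{equation}\label{eq:pk}
\pk(u)=\frac1{2\pi}\log|u|+k_0+k_1\frac{\Re(u_1+iu_2)^4}{|u|^6}+O(|u|^{-4})
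\end{equation}
for some constants $k_0,k_1$. We set $G_0(u,v)=-\pk(u-v)$.

We use the Harnack inequality, the difference estimates for harmonic functions and the Beurling estimate, all as in \cite{LL}. We also use the following standard bound. If the walk is killed on a set containing a path of diameter at least $ct$ within distance $Ct$ of $w$, then its Green function satisfies
\begin{equation}\label{eq:green}
G(w',w)=O(1)\qquad\text{for }\|w'-w\|\ge ct .
\end{equation}

\subsubsection{Spanning trees}

For a rectangle $\Lambda\subset\Z^2$, identify all vertices outside $\Lambda$ to a root $s$. Let $\P_\Lambda$ be the law of the uniform spanning tree $\mc T$ of this graph, oriented towards $s$, and let $G_\Lambda$ be the inverse of the Dirichlet Laplacian. The \emph{branch} of $u$ is the path from $u$ to the root. Its second vertex is the \emph{parent} of $u$, and $u$ is a \emph{descendant} of every later vertex on it.

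As $\Lambda=B(L)$ increases to $\Z^2$, $\P_\Lambda$ converges to the law $\P$ of a one-ended spanning tree \cite{Pem}, which we orient towards infinity. This law is invariant under lattice symmetries. Each vertex has finitely many descendants, so parents and descendant relations of fixed vertices also converge in law.

For a set $K$ of vertices of the wired graph, let $Z(K)$ be the number of spanning forests rooted at $K$. Here $s$ is an ordinary vertex if $s\notin K$. Let $Z$ be the number of spanning trees. Wilson's algorithm \cite{Wilson} gives two identities for a self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_n)$.
\begin{enumerate}
\item[(W1)] If $\gamma$ meets $K$ exactly at its two endpoints, then $Z(K\cup\gamma)/Z(K)$ is the probability that the walk from $\gamma_1$, stopped on $K$, has loop erasure $(\gamma_1,\dots,\gamma_n)$.
\item[(W2)] The sum of $Z(K\cup\gamma)/Z(K)$ over the paths from $v$ to $u$ that avoid $K$ is the Green function $G(v,u)$ of the walk killed on $K$.
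\end{enumerate}

\subsubsection{Sandpiles}

Given $h\in\{0,1,2,3\}^\Lambda$, declare $s$ burnt, and repeatedly burn any vertex whose height is at least its number of unburnt neighbors. The configuration is \emph{recurrent} if every vertex burns. The uniform measures $\nu_\Lambda$ on recurrent configurations converge to a measure $\nu$ on $\{0,1,2,3\}^{\Z^2}$ \cite{AJ}.

\subsection{Heights and descendants}

Let $n(x)\in\{1,2,3,4\}$ be the number of neighbors of $x$ that are not descendants of $x$. For $a\in\{0,1,2,3\}$, set
$$\psi_a(n)=\frac{{\bf 1}\{n\ge4-a\}}n,\qquad \psi_a(0)=0,\qquad O_a(x)=\psi_a(n(x)).$$
Let $\mc B(x,x')$ be the event that neither of $x,x'$ is a descendant of the other, while each has a neighbor that is a descendant of the other.

\begin{lem}\label{Lem:burn}
We have $\nu(h(x)=a)=\E O_a(x)$. If $\|x-x'\|\ge2$, then
$$\big|\nu(h(x)=a,h(x')=b)-\E[O_a(x)O_b(x')]\big|\le\P(\mc B(x,x')).$$
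\end{lem}

\begin{proof}
It suffices to work in $\Lambda$. Let $\eta$ denote the heights away from $x,x'$. If $(\eta,a,b)$ is recurrent, then $\eta$ burns completely when $s,x,x'$ are all declared burnt.

Burn such an $\eta$ in three stages, igniting $s$, then $x$, then $x'$. The Majumdar--Dhar rule \cite{MD92} assigns to each vertex, according to its height, a parent among the neighbors burnt at the preceding step. This maps these $\eta$ bijectively onto the forests with three trees $\mc T_s,\mc T_x,\mc T_{x'}$, and the three trees span the sets burnt in the three stages. The same holds with $x$ and $x'$ exchanged.

Let $k$ and $l$ count the neighbors of $x$ in $\mc T_s$ and $\mc T_{x'}$. Let $k'$ and $l'$ count the neighbors of $x'$ in $\mc T_s$ and $\mc T_x$. Put $\phi_a(n)=n\psi_a(n)$. The configuration $(\eta,a,b)$ is recurrent if and only if one of $x,x'$ can burn after the first stage and the other after the second. Both orders work exactly when $\phi_a(k)\phi_b(k')=1$. So the number of recurrent configurations with these two heights is the sum over forests of
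$$\phi_a(k)\phi_b(k'+l')+\phi_a(k+l)\phi_b(k')-\phi_a(k)\phi_b(k').$$

A spanning tree is a forest together with parents for $x$ and $x'$ that create no cycle. Hence $Z\,\E_\Lambda[O_a(x)O_b(x')]$ is the sum over forests of
$$kk'\psi_a(k+l)\psi_b(k'+l')+kl'\psi_a(k)\psi_b(k'+l')+lk'\psi_a(k+l)\psi_b(k').$$
The first summand minus the second is
$$-kk'\big(\psi_a(k)-\psi_a(k+l)\big)\big(\psi_b(k')-\psi_b(k'+l')\big).$$
This is at most $kk'$ in absolute value, and it vanishes unless $l,l'\ge1$. In that case the $kk'$ trees obtained by attaching both $x$ and $x'$ to $\mc T_s$ lie in $\mc B(x,x')$, which proves the inequality. Since $\sum_b\psi_b(n)=1$ for $n\ge1$, the difference sums to zero over $b$. This gives the one-site formula.
\end{proof}

For dyadic $\rho$, define the truncation $O_a^\rho(x)$ in the same way as $O_a(x)$, but count a neighbor as a descendant only if its branch reaches $x$ without leaving $B(x,\rho-1)$.

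\subsection{Patterns and Laplacian determinants}

A \emph{pattern} in a box is a set $E$ of oriented edges with endpoints in the box, such that $\P(E):=\P(E\subset\mc T)>0$. The oriented edges that a spanning tree of a larger wired rectangle has in the box always form a pattern.

Let $\Delta_E$ be obtained from $\Delta$ by setting $\Delta_Ef(u)=f(u)-f(v)$ for each $(u,v)\in E$. It generates the walk that is forced to follow the edges of $E$. The matrix $V_E=\Delta_E-\Delta$ has finite support and annihilates constants. By the directed matrix-tree theorem, $\P_\Lambda(E)=\det(\Id+V_EG_\Lambda)$. Adding a function of $v$ alone to the kernel $G_\Lambda(u,v)$ does not change this determinant, so in the limit
$$\P(E)=\det(\Id+V_EG_0).$$

Let $\Q$ be a law on spanning trees oriented towards a root outside $B(x,\sigma)$, or towards infinity. We call $\Q$ \emph{regular in $B(x,\sigma)$ with kernel $R$} if $R(u,v)$ is harmonic in each variable on that box, $\|R\|_\infty\le C_0$, and
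$$\Q(E)=\det(\Id+V_E(G_0+R))$$
for every pattern $E$ in $B(x,\sigma/2)$. Here $C_0$ is a fixed constant, large enough for the examples in Section \ref{Sec:det}. With $\nabla$ denoting centered differences, we write
$$\mc LR=\sum_{i=1}^2\nabla_{u_i}\nabla_{v_i}R(x,x)=O(\|R\|_\infty\sigma^{-2}).$$

\section{Statement of Main Results}

The proof rests on three propositions. The first measures how non-local the heights are. Let $N(x;\sigma,\rho)$ be the number of components of the restriction of $\mc T$ to $A(x;\sigma,\rho)$ that meet both boundary squares.

\begin{prop}\label{Prop:arms}
For all integers $1\le\sigma\le\rho$,
$$\P(N(\sigma,\rho)\ge3)\le C(\sigma/\rho)^2,\qquad \P(N(\sigma,\rho)\ge4)\le C(\sigma/\rho)^{5/2}.$$
\end{prop}

The second says that a single coefficient governs both the response of a height to distant boundary conditions and the covariance of two truncated heights.

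\begin{prop}\label{Prop:response}
There are numbers $\kappa_a(\rho)=O(\log\rho)$, indexed by dyadic $\rho$, with the following properties.

(i) Let $\Q$ be regular in $B(x,\sigma)$ with kernel $R$, where $\sigma\ge64$, and let $\rho$ be the largest dyadic integer not exceeding $\sigma/16$. If $F=O_a(x)$, or $F=O_a^{\rho'}(x)$ with $\rho'\ge\rho$, then
$$\Q(F)=\E F+\kappa_a(\rho)\,\mc LR+O(\sigma^{-2}).$$

(ii) If $\rho\le\|x-x'\|/64$ and $r=|x-x'|$, then
$$\Cov\big(O_a^\rho(x),O_b^\rho(x')\big)=-\frac{\kappa_a(\rho)\kappa_b(\rho)}{2\pi^2r^4}+O\Big(\frac{\log r}{r^4}\Big).$$
\end{prop}

By (i), the coefficient can be computed with any convenient boundary condition. The half-plane gives

\begin{prop}\label{Prop:half}
We have $\kappa_a(\rho)=-4\pi\omega_a\log\rho+O(1)$, where
$$\omega_0=0,\qquad\omega_1=\frac{\pi-2}{2\pi^3},\qquad\omega_2=\frac{8-\pi}{4\pi^3},\qquad\omega_3=-\frac{\pi+4}{4\pi^3}.$$
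\end{prop}

It then remains to remove the truncation, which leads to

\begin{thm}\label{Thm:main}
For $a,b\in\{0,1,2,3\}$, as $r=|x-x'|\to\infty$,
$$\nu(h(x)=a,h(x')=b)-\nu(h(x)=a)\,\nu(h(x')=b)=-8\,\omega_a\omega_b\frac{\log^2r}{r^4}+O\Big(\frac{\log r}{r^4}\Big),$$
uniformly in the direction of $x-x'$. In particular,
$$\Cov_\nu(h(x),h(x'))=-\frac9{2\pi^4}\,\frac{\log^2r}{r^4}+O\Big(\frac{\log r}{r^4}\Big).$$
\end{thm}

These are the leading terms predicted in \cite{JPR}, where the heights are numbered from $1$ to $4$. For instance, $8\omega_1^2=p_0^2/2$.

\section{Ratios of Laplacian determinants}\label{Sec:det}

We expand $\Q(E)/\P(E)$ uniformly over patterns $E$. We then check that several conditioned trees are regular, and treat two patterns in distant boxes.

\subsection{Interpretation in terms of loops}

The following informal picture is not used in the proofs. If a neighbor of $x$ is a descendant of $x$, its branch closes a loop at $x$. This loop has diameter of order $\rho$ with probability of order $\rho^{-2}$. It acts on harmonic functions like a conductor, whose polarizability is of order $\rho^2$. Every dyadic scale below $r$ therefore contributes equally to the response at distance $r$. This gives one factor $\log r$ at each of the two sites.

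\subsection{Poisson operators}

We take the center to be $0$. For a pattern $E$ in $B(\rho)$ whose edges start in $B(\rho-1)$, where $\rho\ge2$, set
$$T_E=(\Id+V_EG_0)^{-1}V_E .$$
This matrix is indexed by $B(\rho)$ and annihilates constants. We have no control on its entries, but it is bounded on harmonic functions.

\begin{lem}\label{Lem:T}
If $f$ and $g$ are harmonic on $B(4\rho)$, then $|\langle g,T_Ef\rangle|\le C\|f\|_\infty\|g\|_\infty$, with norms taken on $B(4\rho)$.
\end{lem}

\begin{proof}
Let $\varphi=-G_0T_Ef$. Then $V_E(f+\varphi)=T_Ef=-\Delta\varphi$, so $\Delta_E(f+\varphi)=0$ inside $B(4\rho)$. Outside $B(\rho)$ the function $\varphi$ is harmonic, and at infinity it is a multiple of $\pk$ up to $o(1)$. Replacing $f$ by $-f$ if necessary, we may assume that $\varphi$ is bounded below. By recurrence, $\varphi\ge m:=\min_{B(\rho)}\varphi$ everywhere.

The walk generated by $\Delta_E$ leaves every box, because $\P(E)>0$. The minimum principle therefore gives $w$ with $\|w\|=2\rho$ and $(f+\varphi)(w)\le m+\|f\|_\infty$. Thus $\varphi(w)-m\le2\|f\|_\infty$. By the Harnack inequality,
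$$0\le\varphi-m\le C\|f\|_\infty\quad\text{on }A(3\rho/2,3\rho).$$
Green's identity writes $\langle g,T_Ef\rangle=-\sum_{B(2\rho)}g\,\Delta(\varphi-m)$ as a sum over the $O(\rho)$ edges leaving $B(2\rho)$. By the difference estimates, each term is $O(\|f\|_\infty\|g\|_\infty/\rho)$.
\end{proof}

Call $F$ \emph{$\rho$-local} if it is a function of the parents of the vertices in $B(\rho-1)$. Call it \emph{symmetric} if it is invariant under the eight symmetries of the box. Summing over the possible assignments $E$ of these parents, set
$$T_F=\sum_EF(E)\,\P(E)\,T_E .$$

\begin{lem}\label{Lem:expand}
Let $F$ be $\rho$-local, and let $\theta=\rho/\sigma\le1/16$.

(i) If $\Q$ is regular in $B(\sigma)$ with kernel $R$, then $\Q(|F|)\le C\,\E|F|$ and
$$\Q(F)=\E F+\Tr(T_FR)+O\big(\E|F|\,\|R\|_\infty^2\,\theta^3\big).$$

(ii) If $F$ is symmetric, there is a number $\kappa(F)=O(\rho^2\E|F|)$ such that, for every kernel $R$ harmonic in each variable on $B(\sigma)$,
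$$\Tr(T_FR)=\kappa(F)\,\mc LR+O\big(\E|F|\,\|R\|_\infty\,\theta^3\big).$$
\end{lem}

\begin{proof}
Let $\Gamma=\{w:\|w\|=8\rho\}$, and let $\Pi(u,w)$ be the probability that the walk from $u$ first hits $\Gamma$ at $w$. Then $\Pi(u,w)\le C/\rho$ for $u\in B(4\rho)$. A kernel that is harmonic in its first variable factors as $R=\Pi\,R|_\Gamma$. Therefore
\begin{equation}\label{eq:fred}
\frac{\Q(E)}{\P(E)}=\det(\Id+T_ER)=\det(\Id+S),\qquad S(w,w')=\langle R(w,\cdot),T_E\Pi(\cdot,w')\rangle,
\end{equation}
where $S$ is indexed by $\Gamma$. By Lemma \ref{Lem:T}, for any kernel harmonic in each variable,
\begin{equation}\label{eq:trace}
|\Tr(T_ER)|=|\Tr S|\le C\max_{B(8\rho)^2}|R| .
\end{equation}

(i) Put $\eps=\|R\|_\infty$. We may replace $R(u,v)$ by $R(u,v)-R(0,v)$, since this does not change $T_ER$. On $B(8\rho)^2$ we then have
$$R(w,0)=O(\eps\theta),\qquad R(w,v)-R(w,0)=O(\eps\theta^2).$$
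Hence $S=S_1+S_2$, where $S_1$ has rank at most one and entries $O(\eps\theta/\rho)$, and $S_2$ has entries $O(\eps\theta^2/\rho)$.

Expand a $k\times k$ principal minor of $S$ by linearity in the rows. At most one row can come from $S_1$, so Hadamard's inequality bounds the minor by $(k+1)k^{k/2}(C\eps/\rho)^k\theta^{2k-1}$. There are at most $(C\rho)^k/k!$ such minors. Summing over $k\ge2$ and using $\eps\le C_0$, we obtain
$$\det(\Id+S)=1+\Tr(T_ER)+O(\eps^2\theta^3).$$
In particular the ratio \eqref{eq:fred} is bounded. Now sum over $E$.

(ii) Let $R_2$ be the polynomial of total degree two in $(u,v)$ that has the same centered differences as $R$ at $(0,0)$, up to order two. It is harmonic in each variable, and $R-R_2=O(\|R\|_\infty\theta^3)$ on $B(8\rho)^2$. By \eqref{eq:trace} we may replace $R$ by $R_2$.

Since $F$ is symmetric, we may also average $R_2$ over the symmetries of the box, acting simultaneously on $u$ and $v$. The result is a constant plus $\frac12(\mc LR)\,u\cdot v$, and the constant contributes nothing. Take $\kappa(F)=\frac12\sum_{u,v}T_F(v,u)\,u\cdot v$. Its bound follows from \eqref{eq:trace}.
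\end{proof}

\subsection{Conditioned trees}

\begin{lem}\label{Lem:regular}
Let $\Lambda\supset B(x,\sigma)$ with $\sigma\ge64$. Condition $\P_\Lambda$ on an event of positive probability of one of the following types.
\begin{enumerate}
\item[(a)] The state of every unoriented edge not contained in $B(x,\sigma)$ is prescribed.
\item[(b)] The tree contains a given subtree $K\ni s$ disjoint from $B(x,\sigma-1)$.
\item[(c)] The parents of the vertices of a set $K\ni s$, disjoint from $B(x,\sigma-1)$, are prescribed. They all lie in $K$, except for the parent $p'$ of one vertex $p$. Moreover the branch of $p'$ first meets $K$ at a given vertex $p''$. Here $\|p-x\|=\|p''-x\|=\sigma$.
\end{enumerate}
Then the conditional law is regular in $B(x,\sigma/8)$.
\end{lem}

\begin{proof}
In cases (a) and (b) the conditional law is the uniform spanning tree of a graph that agrees with $\Z^2$ inside the box. Let $G$ be its Green function, and fix $v\in B(x,\sigma/4)$. Let $M$ be the maximum of $G(\cdot,v)$ on the square $\Gamma$ of radius $\lfloor\sigma/2\rfloor$ about $x$.

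By the maximum principle, $G(\cdot,v)\le M$ outside $\Gamma$. Inside $\Gamma$ it is at most $M$ plus the Green function of the walk killed on $\Gamma$. So $M+C-G(\cdot,v)$ is nonnegative and harmonic on $A(x;\sigma/3,3\sigma/4)$, and it equals $C$ at a point of $\Gamma$. By the Harnack inequality, $G(\cdot,v)$ has bounded oscillation on $\Gamma$. The same is true of $G_0(\cdot,v)$. Hence
$$R(u,v)=(G-G_0)(u,v)-(G-G_0)(x,v)$$
is bounded on $B(x,\sigma/4)^2$, and it is the required kernel.

In case (c) we have a uniform forest rooted at $K$, conditioned on $p'$ lying in the tree of $p''$. Let $G$ be the Green function of the walk killed on $K$, and let $H(u)$ be the probability that this walk, started at $u$, ends at $p''$. Given a pattern $E$, the hitting probability becomes $H_E=(\Id+GV_E)^{-1}H$. By the formula for a rank-one perturbation, the conditional probability of $E$ is
$$\det(\Id+V_EG)\frac{H_E(p')}{H(p')}=\det(\Id+V_E\tilde G),\qquad\tilde G(u,v)=G(u,v)-\frac{H(u)G(p',v)}{H(p')}.$$

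It remains to bound the last fraction for $u,v\in B(x,\sigma/8)$. Let $\alpha$ be the probability that the walk from $p'$ reaches $B(x,\sigma/4)$ before $K$. The Harnack inequality gives $H(p')\ge c\alpha H(u)$. Since $K$ contains a path from $p''$ to $s$, \eqref{eq:green} gives $G(p',v)\le C\alpha$.
\end{proof}

Combine case (a) with Lemma \ref{Lem:expand}(i) and let $\Lambda\uparrow\Z^2$. If $\mc A$ depends on the unoriented edges in $B(x,\rho)$, and $\mc A'$ depends on finitely many unoriented edges outside $B(x,256\rho)$, we get
\begin{equation}\label{eq:decouple}
\P(\mc A\cap\mc A')\le C\,\P(\mc A)\,\P(\mc A').
\end{equation}

\subsection{Two boxes}

\begin{lem}\label{Lem:two}
Let $d=\|x-x'\|$ and $r=|x-x'|$. Let $F$ be symmetric and $\rho$-local about $x$, and let $F'$ be symmetric and $\rho'$-local about $x'$. If $\theta=\rho/d$ and $\theta'=\rho'/d$ are at most $1/64$, then
$$\Cov(F,F')=-\frac{\kappa(F)\kappa(F')}{2\pi^2r^4}+O\big(\E|F|\,\E|F'|\,\theta^2\theta'^2(\theta+\theta')\big).$$
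\end{lem}

\begin{proof}
Normalize so that $\E|F|=\E|F'|=1$. For patterns $E$ near $x$ and $E'$ near $x'$,
$$\P(E\mid E')=\det\big(\Id+V_E(G_0-G_0T_{E'}G_0)\big).$$
Set $g_u(w)=G_0(u,w)-G_0(x,w)$ and $f_v(w)=G_0(w,v)-G_0(x',v)$. These are bounded for $u,v\in B(x,d/4)$ and $w\in B(x',d/4)$, and $f_v=O(\theta')$ on $B(x',4\rho')$. So $\P(\cdot\mid E')$ is regular in $B(x,d/4)$ with kernel
$$R_{E'}(u,v)=-\langle g_u,T_{E'}f_v\rangle,$$
and $\|R_{E'}\|_\infty=O(\theta')$ by Lemma \ref{Lem:T}. Apply Lemma \ref{Lem:expand}(i) and sum over $E'$:
$$\Cov(F,F')=\Tr(T_F\bar R)+O(\theta'^2\theta^3),\qquad\bar R(u,v)=-\langle g_u,T_{F'}f_v\rangle .$$

Next apply Lemma \ref{Lem:expand}(ii) at $x'$ to the kernel $f_v\otimes g_u$. It gives
$$\bar R(u,v)=-\kappa(F')\,\nabla g_u(x')\cdot\nabla f_v(x')+O(\theta'^3),$$
and the error is harmonic in $u$ and in $v$. Thus $\|\bar R\|_\infty=O(\theta'^2)$ and
$$\mc L\bar R=-\kappa(F')\sum_{i,j}\big(\nabla_i\nabla_j\pk(x-x')\big)^2+O(\theta'^3d^{-2}).$$
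By \eqref{eq:pk}, the sum equals $1/(2\pi^2r^4)+O(r^{-5})$. Lemma \ref{Lem:expand}(ii) at $x$ completes the proof.
\end{proof}

\section{Crossings of annuli}\label{Sec:cross}

We first bound the probability of crossings by components that are not too thin, by comparison with the location of a branch point. A recursion removes this restriction. Proposition \ref{Prop:response} then follows by summing over scales.

\subsection{Thick crossings}

Call $A(t,2t)$ \emph{$\delta$-thick} if every component counted by $N(t,2t)$ has at least $\delta t^2$ vertices.

\begin{lem}\label{Lem:thick}
For every $\eps>0$ there is $\delta>0$ such that, for all $t\ge1$, the annulus $A(t,2t)$ is $\delta$-thick with probability at least $1-\eps$.
\end{lem}

\begin{proof}
Schramm \cite[Section 10]{Schramm} proved that in any subsequential scaling limit the trunks of the tree and of its dual are almost surely disjoint. By compactness this has the following discrete form. Call a vertex of either tree \emph{central} if it lies on a path of that tree whose endpoints are both at distance at least $t/4$ from it. There is $\eta\in(0,1/10)$ such that for large $t$, with probability at least $1-\eps$, no central primal vertex in $B(2t)$ is within distance $2\eta t$ of a central dual vertex.

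Work on this event. A crossing component $\mc C$ contains a central vertex $v$ with $\|v\|=\lfloor3t/2\rfloor$. Consider the edges of the annulus with exactly one endpoint in $\mc C$. Their duals belong to the dual tree, so they contain no cycle, and they have even degree at every face interior to the annulus. Each of them therefore lies on a dual path with both ends at the boundary of the annulus. It follows that none of them lies in $B(v,\eta t)$, so $B(v,\eta t)\subset\mc C$. Bounded values of $t$ are covered by decreasing $\delta$.
\end{proof}

Put $\alpha_3=2$, $\alpha_4=5/2$ and $M=2^{11}$.

\begin{lem}\label{Lem:good}
Let $k\in\{3,4\}$ and $\rho=M^n\sigma$ with $n\ge1$. The probability that $N(\sigma,\rho)\ge k$ and that $A(2\sigma,4\sigma)$ and $A(\rho/4,\rho/2)$ are both $\delta$-thick is at most $C_\delta(\sigma/\rho)^{\alpha_k}$.
\end{lem}

\begin{proof}
Write $A=A(\sigma,\rho)$ and $A'=A(2\sigma,\rho/2)$. Take $v_1,\dots,v_k\in A(2\sigma,4\sigma)$ and $u_1,\dots,u_k\in A(\rho/4,\rho/2)$. Let $\mc A(v,u)$ be the event that the tree paths $\pi_i$ from $v_i$ to $u_i$ lie in $A'$, and in distinct components $\mc C_i$ of $\mc T\cap A$. On the event in the lemma, $\mc A(v,u)$ holds for a fraction at least $c\delta^{2k}$ of all choices of $(v,u)$. So it suffices to bound the average of $\P(\mc A(v,u))$.

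We work in a large box $\Lambda$. Let
$$\Sigma_k=\sum_{\pi_1,\dots,\pi_k}\frac{Z(\pi_1\cup\dots\cup\pi_k)}Z,$$
where the sum is over disjoint self-avoiding paths in $A'$ with the given endpoints. By the \emph{mass} of a family of excursions we mean the sum, over their first edges, of the probability that the walk completes such an excursion.

\emph{Step 1: $\P_\Lambda(\mc A(v,u))\le C\Sigma_k$.} Order the components so that $\mc C_i$ precedes $\mc C_j$ whenever it separates $\mc C_j$ from $\mc C_1$ in $\mc T$. There are at most six orders, and we treat the order $1,\dots,k$.

For $i=2,\dots,k$, follow the tree from $\pi_i$ towards $\pi_1$ until it meets one of the other paths $\pi_j$ or one of $\gamma_2,\dots,\gamma_{i-1}$. Call the resulting path $\gamma_i$. None of the paths at which it can stop meets $\mc C_i$, so $\gamma_i$ leaves $A$. The mass of the excursions from $\pi_i$ that leave $A$ is at most the effective conductance between $A'$ and the complement of $A$, which is $O(1)$. Summing over $\gamma_k,\dots,\gamma_2$ with (W1) gives the claim.

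\emph{Step 2: $\Sigma_4\le C(\sigma/\rho)^{1/2}\Sigma_3$.} By (W2), the sum over $\pi_4$ contributes at most $G(v_4,u_4)$, for the walk killed on $\pi_1\cup\pi_2\cup\pi_3$. By the Beurling estimate, the walk from $v_4$ reaches radius $\rho/8$ with probability at most $C(\sigma/\rho)^{1/2}$. From there, \eqref{eq:green} applies.

\emph{Step 3: $\Sigma_3\le C\,\P_\Lambda(\med(u_1,u_2,u_3)\in\Omega)$.} Here $\Omega=A(4\sigma,16\sigma)$, and the median is the common vertex of the three tree paths between the $u_i$.

Suppose that two disjoint sets $K_1,K_2$ each contain a crossing of $\Omega$. We claim that the excursions from $K_1$ to $K_2$ inside $\Omega$ have mass at least $c$. Start a walk at a uniform point $w$ with $\|w\|=10\sigma$, and kill it on leaving $\Omega$. With probability at least $c$ it makes two successive circuits around the annulus, and so contains such an excursion. The expected number of these excursions is $\sum_{z\in K_1}\E[G_\Omega(w,z)]\,m(z)$, where $m(z)$ is the mass of those starting at $z$. Since $\E[G_\Omega(w,z)]\le C$ for all $z$, the claim follows.

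Apply the claim and (W1) twice: first to join $\pi_3$ to $\pi_1\cup\pi_2$, then to join the remaining path to the rest. Thus at least $cZ(\pi_1\cup\pi_2\cup\pi_3)$ spanning trees contain the three paths and join them inside $\Omega$. In each such tree the median lies in $\Omega$. The tree determines the $\pi_i$, and it determines the two joining paths up to boundedly many choices. This proves Step 3.

\emph{Step 4.} Let $\Lambda\uparrow\Z^2$. For $w,w'\in B(\rho)$, translation invariance gives
$$\sum_{u\in B(\rho)^3}\P(\med(u)=w)\le\sum_{u\in B(3\rho)^3}\P(\med(u)=w').$$
Averaging over $w'$ bounds the left side by $C\rho^4$. Hence the average over $u$ of $\P(\med(u)\in\Omega)$ is at most $C\sigma^2/\rho^2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{Prop:arms}]
Let $g(n)=\sup_\sigma\P(N(\sigma,M^n\sigma)\ge k)$. Passing to a smaller annulus cannot decrease $N$. If one of the two annuli in Lemma \ref{Lem:good} is not $\delta$-thick, we use \eqref{eq:decouple} to separate this event from $\{N(M\sigma,\rho)\ge k\}$ or from $\{N(\sigma,\rho/M)\ge k\}$. With Lemma \ref{Lem:thick} this gives
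$$g(n)\le C_\delta M^{-\alpha_kn}+C\eps\,g(n-1),$$
where $C$ does not depend on $\eps$. Choose $\eps$ with $C\eps\le M^{-\alpha_k}/2$. By induction, $g(n)=O(M^{-\alpha_kn})$.
\end{proof}

Suppose that the branch of a neighbor of $x$ leaves $B(x,\rho-1)$ and then reaches $x$, where $\rho\ge4$. This branch crosses $A(x;2,\rho-1)$ three times, and it leaves the annulus between consecutive crossings. Consequently
\begin{equation}\label{eq:trunc}
O_a(x)=O_a^{\rho'}(x)\ \text{ for all }\rho'\ge\rho,\quad\text{unless }N(x;2,\rho-1)\ge3 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{Prop:response}]
Let $F_2=O_a^2(x)$, and $F_\tau=O_a^\tau(x)-O_a^{\tau/2}(x)$ for dyadic $\tau\ge4$. Each $F_\tau$ is symmetric and $\tau$-local. By \eqref{eq:trunc} and Proposition \ref{Prop:arms}, $\E|F_\tau|\le C\tau^{-2}$. Hence $\kappa(F_\tau)=O(1)$, and we set $\kappa_a(\rho)=\sum_{\tau\le\rho}\kappa(F_\tau)$.

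For (i), apply Lemma \ref{Lem:expand} to each $F_\tau$ with $\tau\le\rho$. The errors add up to $O(\sum_\tau\tau\sigma^{-3})=O(\sigma^{-2})$. The remainder $F-O_a^\rho(x)$ is bounded by the indicator of the event in \eqref{eq:trunc}. This event is $\rho$-local, so it has probability $O(\sigma^{-2})$ under both $\P$ and $\Q$.

For (ii), apply Lemma \ref{Lem:two} to each pair of increments. The errors add up to
$$O\Big(r^{-4}\sum_{\tau,\tau'\le\rho}\frac{\tau+\tau'}r\Big)=O(r^{-4}\log r).\qedhere$$
\end{proof}

\section{The case of the half-plane}\label{Sec:half}

We now prove Proposition \ref{Prop:half}. The half-plane $\{u_2>-m\}$ has Green function $\pk(u-\bar v)-\pk(u-v)$, where $\bar v=(v_1,-2m-v_2)$. Take $\Lambda=[-L,L]\times[-m+1,L]$, with $L$ so large that $G=G_\Lambda$ differs from this function by less than $m^{-10}$ on $\Lambda\cap B(2m)$.

By Lemma \ref{Lem:regular}(b), $\P_\Lambda$ is regular in a box of radius comparable to $m$. By \eqref{eq:pk}, $\mc LR=-1/(4\pi m^2)+O(m^{-3})$. Thus, for a dyadic $\rho$ comparable to $m$,
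\begin{equation}\label{eq:halfresp}
\E_\Lambda O_a(0)=\E O_a(0)-\frac{\kappa_a(\rho)}{4\pi m^2}+O(m^{-2}).
\end{equation}
Write $X\simeq Y$ if $X-Y=c_0+c_1/m+O(m^{-2})$ for some constants $c_0,c_1$, and put
$$\lambda=\frac{\log m}{8\pi^2m^2}.$$
Since $\kappa_a(\rho)=O(\log m)$, by \eqref{eq:halfresp} it suffices to show that $\E_\Lambda O_a(0)\simeq8\pi^2\omega_a\lambda$.

\subsection{A zipper identity}

Let $w_1,w_2,w_3$ lie in counterclockwise order on a bounded face of a planar graph with Green function $G$. Take a dual path, the zipper, from this face to a face incident to $s$, leaving through the boundary arc from $w_1$ to $w_2$. Orient the edges $(u,v)$ that it crosses counterclockwise with respect to its starting point, and set
$$\Xi(f,g)=\sum_{(u,v)}\big(f(u)g(v)-f(v)g(u)\big).$$
Let $Z(w_1w_2|w_3s)$ count the spanning forests with two trees that contain the indicated vertices. Writing $G_i=G(w_i,\cdot)$, we have
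\begin{equation}\label{eq:zip}
Z(w_1w_2|w_3s)/Z=\Xi(G_1-G_3,\,G_2-G_3).
\end{equation}
This is a case of the formulas of \cite{KW}, which come from differentiating Forman's formula \cite{Forman} at the trivial character.

Here is a direct check. By the all-minors matrix-tree theorem \cite{Chaiken}, $Z\,\Xi(G_i,G_j)$ is a sum over the two-tree forests in which $w_i,w_j$ lie in the tree without $s$. Each forest contributes the algebraic number of crossings of the zipper by the path from $w_i$ to $w_j$. The right side of \eqref{eq:zip} is the cyclic sum of these quantities.

If all three points lie in one tree, the contributions cancel. If one of them is joined to $s$, close up the path between the other two by a chord of the face. The resulting curve does not separate the triangle $w_1w_2w_3$ from $s$. The zipper, started in this triangle, crosses only the chord $w_1w_2$. So the pair $(w_1,w_2)$ contributes $1$ and the other pairs contribute $0$.

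We use zippers that, after a fixed initial part, run straight down between the columns $u_1=0$ and $u_1=1$.

\begin{lem}\label{Lem:zip}
Let $\mu,\mu'$ be fixed functions with zero sum, supported on $0$ and its neighbors. Let $P=\sum_w\mu(w)w$ and $P'=\sum_w\mu'(w)w$. Then
$$\Xi(G\mu,G\mu')\simeq-(P_1P'_2-P_2P'_1)\,\lambda .$$
\end{lem}

\begin{proof}
Split $G\mu=f_0+f_1$ and $G\mu'=g_0+g_1$ into the full-plane term and the image term. The summand of $\Xi(f,g)$ is $f\,\partial g-g\,\partial f$, where $\partial f=f(v)-f(u)$. At $u=(0,-t)$ with $1\le t<m$, \eqref{eq:pk} gives
\begin{align*}
f_0&=-\frac{P_2}{2\pi t}+O(t^{-2}),&\partial f_0&=\frac{P_1}{2\pi t^2}+O(t^{-3}),\\
f_1&=f_1(0)+\frac{P_2t}{8\pi m^2}+O(t^2m^{-3}),&\partial f_1&=-\frac{P_1}{8\pi m^2}+O(tm^{-3}),
\end{align*}
with $f_1(0)=P_2/(4\pi m)+O(m^{-2})$. The same holds for $g$ with $P'$.

The initial part of the zipper contributes $\simeq0$. So does $\Xi(f_0,g_0)$, which is a partial sum of a fixed series with terms $O(t^{-3})$. Also $\Xi(f_1,g_1)=O(m^{-2})$. Finally,
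$$f_0\,\partial g_1-g_1\,\partial f_0=-g_1(0)\,\partial f_0-\frac{P_1P_2'-P_2P_1'}{16\pi^2m^2t}+O(m^{-2}t^{-2}+m^{-3}).$$
The first term sums to $\simeq0$, and the second gives half of the stated value. By antisymmetry, $\Xi(f_1,g_0)$ gives the other half.
\end{proof}

\subsection{Counting forests}

Let $y_1,\dots,y_4$ be the neighbors of $0$ in counterclockwise order, and let $e_i$ be the edge from $0$ to $y_i$. Let $Zq_n$ count the forests rooted at $\{0,s\}$ in which exactly $n$ neighbors are joined to $s$. Choosing the parent of $0$ gives
\begin{equation}\label{eq:qn}
\E_\Lambda O_a(0)=\sum_{n\ge4-a}q_n,\qquad q_1+2q_2+3q_3+4q_4=1 .
\end{equation}

Let $\Lambda^\circ$ be the graph with $0$ deleted. For a partition of $\{s,1,2,3,4\}$, consider the spanning forests of $\Lambda^\circ$ with one tree for each block. Square brackets will denote their number divided by $Z$, summed over the distinct images of the partition under the symmetries of the square. Set
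\begin{gather*}
z_1=[s234|1],\qquad z_2=[s34|12],\qquad z_3=[s4|123],\\
z_4=[s12|3|4],\qquad z_5=[s3|12|4],\qquad z_6=[s13|2|4],\qquad z_7=[s2|13|4].
\end{gather*}
By planarity $[s13|24]=0$. Hence
$$q_3=z_1,\qquad q_2=2z_2+z_4+z_6 .$$

\emph{Local relations.} The following events for the edges at $0$ are symmetric and local, so their probabilities are constant up to $O(m^{-2})$ by Lemma \ref{Lem:expand}.
\begin{center}
\begin{tabular}{ll}
Event&Probability\\\hline
degree $1$&$4q_4$\\
degree $2$, opposite edges&$z_1+z_3+2z_2$\\
degree $2$, perpendicular edges&$2(z_1+z_3+z_2)$\\
degree $3$&$2(z_4+z_5+z_6+z_7)$\\
degree $3$, missing edge opposite to the parent&$z_5+2z_6$
\end{tabular}
\end{center}
In particular $q_4=p_0+O(m^{-2})$. Let
$$Y_{ij}=G(y_i,y_j)-G(y_i,0)-G(0,y_j)+G(0,0)$$
be the transfer current matrix of the edges $e_i$. It equals a constant matrix $Y^\infty$ up to $O(m^{-2})$. By the all-minors theorem, $Z$ times its minor with rows $(1,2,4)$ and columns $(3,2,4)$ counts the forests that are completed to a tree both by $e_1,e_2,e_4$ and by $e_3,e_2,e_4$. Adding the rotated minor gives $z_6+z_7$, so $z_6+z_7\simeq0$.

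These relations give $z_2\simeq0$, $z_3\simeq-z_1$ and $z_4\simeq-z_5\simeq2z_6$. Therefore
\begin{equation}\label{eq:local}
q_3\simeq-(z_2+z_3),\qquad q_2\simeq3z_6 .
\end{equation}

\emph{First zipper relation.} Apply \eqref{eq:zip} in $\Lambda$ to the four triples $(0,y_i,y_{i+1})$. A forest with $1\le n\le3$ is counted once, except that those in $z_6$ are counted twice. Each triple has $P_1P_2'-P_2P_1'=1$. Thus $q_1+q_2+q_3+z_6\simeq-4\lambda$. Subtracting this from the last identity in \eqref{eq:qn} gives $q_2+2q_3-z_6\simeq4\lambda$. By \eqref{eq:local},
\begin{equation}\label{eq:q2}
q_2\simeq6\lambda-3q_3 .
\end{equation}

\emph{Second zipper relation.} The graph $\Lambda^\circ$ has $Zq_4$ spanning trees; let $G^\circ$ be its Green function. The matrix $Y$ preserves the functions $\mu$ on $\{y_i\}$ with zero sum. Applying the Laplacian of $\Lambda^\circ$ to $G\mu$ gives $(\Id-Y)\mu$, so that $G^\circ\mu=G(\Id-Y)^{-1}\mu$.

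The eigenvalue of $Y^\infty$ on $(1,0,-1,0)$ and $(0,1,0,-1)$ is $1-2/\pi$, and on $(1,-1,1,-1)$ it is $4/\pi-1$. Hence $(\Id-Y^\infty)^{-1}$ exists on functions with zero sum, and it multiplies the moment $P$ by $\pi/2$.

Apply \eqref{eq:zip} in $\Lambda^\circ$ to the four triples $(y_i,y_{i+1},y_{i+2})$. Before this multiplication each has $P_1P_2'-P_2P_1'=2$. Replacing $Y$ by $Y^\infty$ costs $O(m^{-2})$, and Lemma \ref{Lem:zip} yields
$$z_2+z_3\simeq-4p_0\cdot2\Big(\frac\pi2\Big)^2\lambda=-2\pi^2p_0\lambda .$$

By \eqref{eq:local} and \eqref{eq:q2}, we conclude that
$$q_4\simeq0,\qquad q_3\simeq\frac{\pi-2}{2\pi^3}\,\frac{\log m}{m^2},\qquad q_2+q_3\simeq\frac{8-\pi}{4\pi^3}\,\frac{\log m}{m^2}.$$
With \eqref{eq:qn} and $\sum_aO_a=1$, this proves Proposition \ref{Prop:half}.

\section{Identification of the two-point function}

Let $r=|x-x'|$ be large, and let $\rho$ be the largest dyadic integer not exceeding $\|x-x'\|/512$. Then \eqref{eq:decouple} applies to events in $B(x,\rho)$ and $B(x',\rho)$.

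The difference $W=O_a(x)-O_a^\rho(x)$ is nonzero with probability $O(r^{-2})$. The loop responsible for it may pass close to $x'$, so we cannot simply condition on that loop. We shall condition on everything except the strand nearest to $x'$.

\begin{lem}\label{Lem:tail}
For $F=O_b(x')$ and for $F=O_b^\rho(x')$, we have $\Cov(W,F)=O(r^{-4}\log r)$.
\end{lem}

\begin{proof}
Work in a large box $\Lambda$. Let $\Upsilon$ be the union of the branches of $x$ and its four neighbors; it determines $W$. Its \emph{special} vertices are these five starting points, the root, and the \emph{merge points}, meaning the other vertices where two branches join. There are at most four merge points. The special vertices divide $\Upsilon$ into \emph{arcs}, which include their endpoints.

Let $t$ be the least integer such that $B(x',t)$ meets two distinct arcs, or $t=\rho$ if that is smaller. Then $B(x',t-1)$ meets at most one arc and contains no special vertex.

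\emph{Step 1: conditioning.} We show that
\begin{equation}\label{eq:cond}
\big|\E_\Lambda[W(F-\E F)]\big|\le C\log r\;\E_\Lambda\big[{\bf 1}\{W\ne0\}(1+t)^{-2}\big].
\end{equation}
On $\{t<2^{11}\}$ the trivial bound suffices. Otherwise put $\sigma=\lfloor t/2\rfloor$. If an arc meets $B(x',\sigma)$, let $p$ and $p''$ be its first and last vertices in that box, and let $p'$ be the parent of $p$.

If no arc meets the box, or if $p''\in\{p,p'\}$, reveal all of $\Upsilon$. It avoids $B(x',\sigma-1)$, so this is case (b) of Lemma \ref{Lem:regular}.

Otherwise let $K$ be the vertex set of $\Upsilon$ without the vertices strictly between $p$ and $p''$. Reveal $K$, the parents of its vertices, and $p''$. Consider any tree with these parents in which the branch of $p'$ first meets $K$ at $p''$. It has the same special vertices, and the same arcs apart from the one through $p$. It therefore has the same $t$, $p$, $p''$ and $K$. It also has the same $W$: the descendant relations among the starting points are unchanged, and a path through $p$ leaves $B(x,\rho-1)$ in any case. So we have conditioned on exactly an event of type (c).

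In both cases $W$ and $t$ are determined, and the conditional law is regular in $B(x',\sigma/8)$. By Proposition \ref{Prop:response}(i), the conditional mean of $F-\E F$ is $O(\sigma^{-2}\log\sigma)$. This proves \eqref{eq:cond}.

\emph{Step 2: counting crossings.} We claim that for dyadic $\tau\le\rho$,
\begin{equation}\label{eq:joint}
\limsup_{\Lambda\uparrow\Z^2}\P_\Lambda(W\ne0,\ t\le\tau)\le Cr^{-2}\Big(\frac\tau r\Big)^{5/2}+Cr^{-5/2}\Big(\frac\tau r\Big)^2\log^8r .
\end{equation}
For $\tau\ge\rho/4$ this follows from \eqref{eq:trunc} and Proposition \ref{Prop:arms}. For smaller $\tau$, two arcs meet $B(x',\tau)$.

Consider an annulus that contains no special vertex. The components of $\Upsilon$ in it are paths. Call such a path a \emph{traversal} if $\Upsilon$ continues from one of its ends into the hole and from the other into the exterior. Since $\Upsilon$ is a subtree, distinct traversals lie in distinct components of $\mc T$ in the annulus. So $N$ is at least the number of traversals.

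Removing the traversals cuts $\Upsilon$ into inner and outer pieces, and each traversal joins an inner piece to an outer piece. A piece without starting points has at least one incoming traversal, and at least two if it contains a merge point. It also has an outgoing traversal unless it contains the root. This has three consequences.
\begin{enumerate}
\item[(A)] If $B(x',\rho)$ contains no merge point, then $N(x';2\tau,\rho)\ge4$. Indeed, the two arcs meet the hole in different inner pieces.
\item[(B)] Any sub-annulus of $A(x';2\tau,\rho)$ without merge points has at least three traversals. Indeed, either the two arcs meet the hole in different inner pieces, or one inner piece contains a merge point.
\item[(C)] Suppose that $W\ne0$ and that $B(x',\rho)$ contains a merge point. Then any sub-annulus of $A(x;2,\rho-1)$ without merge points has at least four traversals. The outer piece containing the root accounts for one. The branch that leaves $B(x,\rho-1)$ and returns to $x$ passes through another outer piece, which accounts for two. The merge point in $B(x',\rho)$ adds at least one more.
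\end{enumerate}

If $B(x',\rho)$ contains no merge point, combine (A) with \eqref{eq:trunc}, \eqref{eq:decouple} and Proposition \ref{Prop:arms}. This gives the first term of \eqref{eq:joint}.

Otherwise, fix the dyadic scales of the distances from the merge points to $x$ and to $x'$, treating all distances above $\rho$ as one scale. There are $O(\log^8r)$ choices. For each choice, remove annuli of bounded aspect ratio around these scales. This leaves at most five annuli about each center. They contain no merge points, they are separated enough for \eqref{eq:decouple}, and the products of their aspect ratios are at least $cr$ about $x$ and $cr/\tau$ about $x'$. Now (B), (C) and Proposition \ref{Prop:arms} give the second term.

\emph{Step 3.} Insert \eqref{eq:joint} into \eqref{eq:cond} and let $\Lambda\uparrow\Z^2$:
$$|\Cov(W,F)|\le\frac{C\log r}{r^4}\sum_{\tau\le\rho\ {\rm dyadic}}\Big((\tau/r)^{1/2}+r^{-1/2}\log^8r\Big)\le\frac{C\log r}{r^4}.\qedhere$$
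\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
On $\mc B(x,x')$, delete the edges from $x$ and $x'$ to their parents. Each of the three resulting trees meets both $B(x,1)$ and $B(x',1)$. Hence $N(x;2,\rho)\ge3$ and $N(x';2,\rho)\ge3$. By \eqref{eq:decouple} and Proposition \ref{Prop:arms}, $\P(\mc B(x,x'))=O(r^{-4})$. By Lemma \ref{Lem:burn}, the quantity in the theorem is therefore $\Cov(O_a(x),O_b(x'))+O(r^{-4})$.

Apply Lemma \ref{Lem:tail} at $x$, and then with the roles of $x$ and $x'$ exchanged. Together with Proposition \ref{Prop:response}(ii), this gives
$$\Cov(O_a(x),O_b(x'))=-\frac{\kappa_a(\rho)\kappa_b(\rho)}{2\pi^2r^4}+O\Big(\frac{\log r}{r^4}\Big).$$
Since $\log\rho=\log r+O(1)$, Proposition \ref{Prop:half} yields the first assertion. The second follows from $\omega_1+2\omega_2+3\omega_3=-3/(4\pi^2)$.
\end{proof}

\end{document}
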